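# Irrational Chern–Simons and rho invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chern–Simons invariant of a flat SU(2) connection on a closed 3-manifold can be irrational. These invariants span an infinite-dimensional vector space over $\mathbb Q$, already for integral homology spheres, and so do the Atiyah–Patodi–Singer rho invariants. This disproves the rationality conjecture of Farber and Levine. We also answer the rational simplex question of Cheeger and Simons: for almost all regular spherical tetrahedra with dihedral angle in $\pi\mathbb Q$, the volume is not in $\pi^2\mathbb Q$. Both results follow from a new irrationality theorem for repeated integrals of algebraic functions at roots of unity.

## 1. Introduction

### 1.1. The problem and previous results

Let $M$ be a closed oriented manifold of odd dimension and $\alpha$ a unitary representation of $\pi_1M$. Farber and Levine [FL] gave a homotopy-theoretic formula for the invariant $\rho(M,\alpha)$ of [APS], valid up to a locally constant function of $\alpha$. They conjectured that this function takes rational values [FL, Introduction and end of §10].

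In dimensions $4n+3$ their formula vanishes modulo $\mathbb Z$, so the conjecture says that $\rho(M,\alpha)$ is always rational. For a 3-manifold and an SU(2) representation, this is equivalent to rationality of the Chern–Simons invariant $\operatorname{cs}(M,\alpha)\in\mathbb R/\mathbb Z$. This is the basic case of the rationality question for the classes of Cheeger and Simons [CS]; see also [K3, Problem 3.64]. In the same connection, Cheeger and Simons asked whether a spherical tetrahedron with dihedral angles in $\pi\mathbb Q$ must have volume in $\pi^2\mathbb Q$.

The known results prove rationality in special situations.

- Weinberger [FL, Appendix] showed that the rho invariants of homotopy equivalent manifolds differ by rational numbers.
- Reznikov [Re] showed that the Cheeger–Simons classes of degree at least three of flat bundles on smooth projective varieties are torsion.
- Chern–Simons invariants are rational for Seifert manifolds and for various other families [KK, Au].
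- Kolpakov and Robins [KR] found many tetrahedra with angles in $\pi\mathbb Q$ and volume in $\pi^2\mathbb Q$.

Nozaki, Sato and Taniguchi [NST] conjectured, on numerical evidence, that one particular Chern–Simons invariant is irrational. The existence of any irrational value is recorded as open in September 2026 in [MNT, Remark 1.7].

### 1.2. Results

Let $I\subset\mathbb R$ be a bounded open interval. It contains $\sim 3|I|Q^2/\pi^2$ rationals with denominator at most $Q$. Call a function $\phi:I\cap\mathbb Q\to\mathbb C$ **dispersed** if, for every finite-dimensional $\mathbb Q$-subspace $V\subset\mathbb C$,

$$\#\{\theta\in I\cap\mathbb Q:\ \operatorname{den}\theta\le Q,\ \phi(\theta)\in V\}=o(Q^2).$$

Almost all values of a dispersed function are irrational, and the values span an infinite-dimensional $\mathbb Q$-vector space. The property is unchanged if we multiply each value by a nonzero rational, or add a function with values in a finite-dimensional space. In particular it makes sense for functions defined modulo $\mathbb Q$.

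Consider a knot in $S^3$ with meridian $\mu$ and longitude $\lambda$. A **curved arc** is a real-analytic family $(\alpha_\theta)_{\theta\in I}$ of SU(2) representations of the knot group with

$$\alpha_\theta(\mu)=\operatorname{diag}(e^{2\pi \mathrm i\theta},e^{-2\pi \mathrm i\theta}),\qquad \alpha_\theta(\lambda)=\operatorname{diag}(e^{2\pi \mathrm i\beta(\theta)},e^{-2\pi \mathrm i\beta(\theta)}),$$

where $\beta$ is real-analytic and not affine. If $q\theta\in\mathbb Z$, then $\alpha_\theta$ induces a representation of $\pi_1\Sigma_q$, where $\Sigma_q$ is the $q$-fold cyclic branched cover of the knot.

**Theorem 1.** *For every curved arc, the functions*

$$\theta\mapsto \operatorname{cs}(\Sigma_{\operatorname{den}\theta},\alpha_\theta),\qquad \theta\mapsto\rho(\Sigma_{\operatorname{den}\theta},\alpha_\theta)$$

*are dispersed. The figure-eight knot has a curved arc with $I=(1/6,1/3)$.*

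**Corollary 2.** *The Chern–Simons invariants of SU(2) representations of integral homology 3-spheres span an infinite-dimensional subspace of $\mathbb R/\mathbb Q$. So do their rho invariants. The Farber–Levine conjecture is false in every dimension $4n+3$.*

**Theorem 3.** *The following functions are dispersed.*

(a) *$\pi^{-2}$ times the volume of the regular spherical tetrahedron with dihedral angle $2\pi\theta\in(\arccos\frac13,\pi)$.*

(b) *For each fixed $k\ge2$, the function on $(0,1)$ given by $\sum_{n\ge1} n^{-k}\sin 2\pi n\theta$ if $k$ is even, and by $\sum_{n\ge1} n^{-k}\cos2\pi n\theta$ if $k$ is odd.*

For $k=2$, part (b) shows that the values of the Lobachevsky function at rational multiples of $\pi$ have infinite rank over $\mathbb Q$, as Milnor's conjecture [Mi] predicts. Related independence results are known for Hurwitz zeta values [CDT, LL]. Passing from those values to the ones in (b) introduces cyclotomic coefficients, so those results do not give infinite rank here.

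Throughout, $z=e^u$ and a prime denotes $d/du$. A function $f(u)$ algebraic over $\mathbb C(z)$ is **degenerate** if, for some constant $c$, the primitives of $f-c$ are algebraic over $\mathbb C(z)$. All the results above follow from the next theorem.

**Theorem 4.** *Let $w$ be holomorphic on a connected neighbourhood of $2\pi\mathrm iI$. Suppose that for some $k\ge1$ the derivative $w^{(k)}$ is algebraic over $\mathbb Q(z)$ and nondegenerate. Then $\theta\mapsto w(2\pi\mathrm i\theta)$ is dispersed.*

The proof does not single out an individual irrational value. It also does not treat the volumes or Chern–Simons invariants of complete hyperbolic metrics.

### 1.3. Method

There are on the order of $Q^2$ roots of unity of order at most $Q$, and each has degree at most $Q$. We exploit this gap with an interpolation determinant.

There are two obstacles. First, nothing is known about the denominators of the hypothetical rational values. We therefore fix $Q$ and let the order of vanishing tend to infinity. Second, the intermediate derivatives of $w$ may take unrelated transcendental values. We treat them as free parameters. This costs little, because the solutions $w(u)+\sum_{0<j<k}c_j(u-a)^j$ depend polynomially on the point $a$.

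Interpolation determinants are due to Laurent [La]. Our zero estimate is a Wronskian argument in the style of Shidlovskii and Bertrand–Beukers [BB]. Passing to a subspace of extremal slope is familiar from Faltings–Wüstholz [FW]. We prove the versions we need.

## 2. A counting theorem: statement and preparations

**Theorem 5.** *Let $k\ge1$, $m>r\ge1$ and $0<\tau<1/2$. Let $w_1,\dots,w_m$ be holomorphic on the disc $\Omega=\{|u-u_*|<5\tau\}$. Suppose that each $f_i=w_i^{(k)}$ is algebraic over $\mathbb Q(z)$, and that $\sum c_if_i$ is nondegenerate for every nonzero $c\in\mathbb C^m$. Then the number of $\theta\in\mathbb Q$ with*

$$\operatorname{den}\theta\le Q,\qquad |2\pi\mathrm i\theta-u_*|\le\tau,\qquad \dim_{\mathbb Q}\sum_i\mathbb Q\,w_i(2\pi\mathrm i\theta)\le r$$

*is $O\big(Q^{1+3(r+2)/(m-r)}\big)$.*

We keep these hypotheses throughout §§2–3.

### 2.1. The differential module

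Put $K=\mathbb Q(z,f_1,\dots,f_m)$ and $d=[K:\mathbb Q(z)]$. Write $K=\mathbb Q(z,\xi)$ with $\xi$ integral over $\mathbb Z[z]$. Let $\Phi(z,X)\in\mathbb Z[z,X]$ be its monic minimal polynomial, and put $R=\mathbb Z[z,\xi]$. Elements of $R$ are holomorphic on $\Omega$.

Choose a nonzero $\delta\in z\mathbb Z[z]$ such that $\delta/\Phi_X(z,\xi)$ and all $\delta f_i$ lie in $R$. Then $\delta\, d/du$ preserves $R$. Consider the smooth curve

$$\mathcal C=\{(z_0,\xi_0)\in\mathbb C^2:\Phi(z_0,\xi_0)=0,\ \delta(z_0)\ne0\},$$

on which $u=\log z$ is a local coordinate. The points of $\Omega$ where $\delta\neq0$ embed in $\mathcal C$, and we denote their image by $\Omega^\circ$.

For each $P\in\mathcal C$, the field $K$ embeds in the meromorphic germs at $P$. Let $\mathcal O_P\subset K$ be the ring of elements holomorphic at $P$. It is either a discrete valuation ring or all of $K$.

Introduce variables $Y_{ij}$ for $1\le i\le m$ and $0\le j<k$. Extend $d/du$ to a derivation $\nabla$ of $K[Y]$ by

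$$\nabla Y_{ij}=Y_{i,j+1}\quad(j<k-1),\qquad \nabla Y_{i,k-1}=f_i.$$

For $\ell\ge1$, let $\mathcal M=K[Y]_{\le\ell}$ be the space of polynomials of total degree at most $\ell$. A **submodule** is a $K$-subspace of $\mathcal M$ stable under $\nabla$.

If $\mathcal N$ is a submodule, then $\mathcal N\cap\mathcal O_P[Y]$ is a direct summand of the free module $\mathcal O_P[Y]_{\le\ell}$. We call an $\mathcal O_P$-basis of it a **local basis**. The values at $P$ of a local basis are linearly independent. Their complex span is the **fibre** $\mathcal N_P\subset\mathbb C[Y]$.

For $S\subset\mathbb C^{mk}$, let $\operatorname{rk}(\mathcal N_P,S)$ be the dimension of the span of the evaluation functionals $\operatorname{ev}_y$, $y\in S$, on $\mathcal N_P$. Equivalently, it is the dimension of the space of restrictions to $S$ of elements of $\mathcal N_P$.

Given $P\in\mathcal C$ and $y\in\mathbb C^{mk}$, let $v_i$ be the germ at $P$ with $v_i^{(k)}=f_i$ and $v_i^{(j)}(P)=y_{ij}$ for $j<k$. For $F\in\mathcal O_P[Y]$, let $F^{P,y}$ be the germ obtained by substituting $Y_{ij}=v_i^{(j)}$. Its $t$-th derivative at $P$ is $(\nabla^tF)(P,y)$. Hence, for any submodule $\mathcal N$,

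$$\sum_y a_y\operatorname{ev}_y=0\text{ on }\mathcal N_P\quad\Longrightarrow\quad\sum_y a_yF^{P,y}=0\ \text{ for all }F\in\mathcal N\cap\mathcal O_P[Y].\tag{1}$$

### 2.2. A constant rank property

Let $K_{\mathbb C}=\mathbb C(z,\xi)$, a field of meromorphic functions on $\Omega$. Define functions $g_{ij}$ on $\Omega$ by

$$G_i(X)=\sum_{j<k}w_i^{(j)}(u)\frac{(X-u)^j}{j!}=\sum_{j<k}g_{ij}(u)X^j.$$

Differentiating in $u$ gives

$$G_i(X)'=f_i\,\frac{(X-u)^{k-1}}{(k-1)!}.\tag{2}$$

So $g_{ij}'$ is a nonzero constant multiple of $u^{k-1-j}f_i$.

**Lemma 6.** *The functions $u$ and $g_{ij}$ are algebraically independent over $K_{\mathbb C}$.*

*Proof.* The function $u=\log z$ is transcendental over $K_{\mathbb C}$. We use Ostrowski's theorem [Os]: if $E\supset\mathbb C$ is a differential field of meromorphic functions, and some primitives of elements of $E$ are algebraically dependent over $E$, then a nontrivial $\mathbb C$-linear combination of them lies in $E$.

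Take $E=K_{\mathbb C}(u)$. If the lemma fails, there is $h\in E$ with

$$h'=\sum_{j=0}^n\varphi_ju^j,$$

where each $\varphi_j$ is a linear combination of the $f_i$, and $\varphi_n$ is a nontrivial one.

If $p\in K_{\mathbb C}[u]$ is monic and irreducible, then $p'$ is nonzero and has smaller degree in $u$. A pole of $h$ at $p$ would therefore give a pole of $h'$. So $h=\sum h_ju^j$ is a polynomial, and

$$h_j'+(j+1)h_{j+1}=\varphi_j,\qquad\text{with }\varphi_j=0\text{ for }j>n.$$

If $h$ had degree $a\ge n+2$, then $h_a$ would be a nonzero constant and $h_{a-1}'=-ah_a$. This would put $u$ in $K_{\mathbb C}$. Hence $\deg h\le n+1$ and $h_{n+1}$ is constant. But then $\varphi_n=h_n'+(n+1)h_{n+1}$ is degenerate, a contradiction. ∎

For $\gamma\in\mathbb C^m$, put

$$A_\gamma=\{y\in\mathbb C^{mk}:y_{i0}=\gamma_i\text{ for all }i\}.$$

This set of initial conditions prescribes the values and leaves the derivatives free.

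**Lemma 7.** *For each nonzero submodule $\mathcal N$ there is an integer $b(\mathcal N)\ge1$ such that*

(a) *$\operatorname{rk}(\mathcal N_P,A_\gamma)=b(\mathcal N)$ for all $P\in\Omega^\circ$ and $\gamma\in\mathbb C^m$;*

(b) *$\operatorname{rk}(\mathcal N_P,A_\gamma)\le b(\mathcal N)$ for all $P\in\mathcal C$ and $\gamma\in\mathbb Q^m$.*

*Proof.* Let $\tilde K=K_{\mathbb C}(u,(g_{ij}))$, and extend $\nabla$ to $\tilde K[Y]$. Put

$$H_i(X)=\sum_{j<k}Y_{ij}\frac{(X-u)^j}{j!}-G_i(X)=\sum_{j<k}H_{ij}X^j.$$

By the computation that gave (2), $\nabla H_{ij}=0$. The $H_{ij}$ are obtained from the $Y_{ij}$ by an affine substitution which is holomorphic and invertible at every point of $\Omega$. Thus the monomials in $H$ of degree at most $\ell$ form a basis of $\tilde K[Y]_{\le\ell}$, in which $\nabla$ acts on coefficients.

Take the reduced echelon basis of the $\nabla$-stable space $\tilde K\mathcal N$ in these coordinates. The derivative of each basis vector lies in the space and vanishes in all pivot positions, so it is zero. Hence $\tilde K\mathcal N$ is spanned by the complex vector space

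$$\mathcal H=\tilde K\mathcal N\cap\mathbb C[H].$$

Regard $\mathcal H$ as a space of polynomial functions on $\mathcal E=(\mathbb C[X]_{<k})^m$.

Let $a\in\mathbb C$ and $p\in\mathcal E$. By Lemma 6, there is an automorphism of $\tilde K$ over $K_{\mathbb C}$ with

$$u\mapsto u-a,\qquad G_i(X)\mapsto G_i(X+a)-p_i(X).$$

Extend it to $\tilde K[Y]$ by fixing $Y$. It preserves $\tilde K\mathcal N$ and sends $H_i(X)$ to $H_i(X+a)+p_i(X)$. So $\mathcal H$ is invariant under translations of $\mathcal E$ and under shifts of the variable $X$.

These maps permute transitively the affine subspaces $\{p\in\mathcal E:p(a)=c\}$, for $a\in\mathbb C$ and $c\in\mathbb C^m$. The restrictions of $\mathcal H$ to all these subspaces therefore have the same dimension $b$. The subspaces cover $\mathcal E$, so $b\ge1$.

Let $P\in\Omega^\circ$ have coordinate $u_0$. A basis of $\mathcal H$, expressed in $Y$, is holomorphic at $P$ with independent values there. It therefore differs from a local basis of $\mathcal N$ by an invertible holomorphic matrix. So the substitution $y\mapsto H(u_0,y)$ identifies $\mathcal H$ with $\mathcal N_P$. It maps $A_\gamma$ onto $\{p:p(u_0)=\gamma-(w_i(u_0))_i\}$. This proves (a).

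For rational $\gamma$, the substitution $Y_{i0}=\gamma_i$ is a $K$-linear map on $\mathcal N$. Let $b_1$ be its rank. Specializing its matrix in a local basis gives $\operatorname{rk}(\mathcal N_P,A_\gamma)\le b_1$ for all $P\in\mathcal C$. Equality holds when $z(P)$ is transcendental, because evaluation at $P$ is then injective on $K$. Such points exist in $\Omega^\circ$, so $b_1=b$. ∎

### 2.3. Taylor coefficients

Suppose $\zeta=z(P)$ is a root of unity. We use the local coordinate $x$ at $P$ defined by

$$z=\zeta+\delta(\zeta)^2x,$$

and write $[x^t]$ for the coefficient of $x^t$. Put $D_T=\operatorname{lcm}(1,\dots,T)$, so that $\log D_T=O(T)$.

**Lemma 8.** *There is $\varepsilon\in(0,1)$, independent of $\ell$, such that the following hold for every such $P$, every $F\in R[Y]_{\le\ell}$, every integer $n_0\ge1$ and every $y\in n_0^{-1}\mathbb Z^{mk}$.*

(a) *For $t<T$, the number $(n_0D_T^k)^\ell[x^t]F^{P,y}$ is an algebraic integer.*

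(b) *$\sigma([x^t]F^{P,y})=[x^t]F^{\sigma P,y}$ for all $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$.*

(c) *$F^{P,y}$ is holomorphic on a neighbourhood of $|x|\le\varepsilon$. On this disc, $|z|\le2$ and $|u-u(P)|\le\tau$.*

*Proof.* This is Eisenstein's argument. Put $\mathfrak o=\mathbb Z[\zeta,\xi(P)]$ and $\delta_0=\delta(\zeta)$. Substitute $\xi=\xi(P)+\delta_0\eta$ in $\Phi=0$ and divide by $\delta_0\Phi_X(P)$. Since $\delta/\Phi_X\in R$, the result has the form

$$\eta=\Psi(x,\eta),\qquad \Psi\in(x,\eta^2)\,\mathfrak o[x,\eta].$$

The coefficients of $\Psi$ are the values at $P$ of finitely many fixed elements of $R$. They are bounded independently of $P$, because $|\zeta|=1$. Solving recursively gives $\eta\in x\mathfrak o[[x]]$, with a convergent majorant independent of $P$.

Similarly $\delta(z)=\delta_0(1+xg(x))$, where $g\in\mathfrak o[x]$ has bounded degree and bounded coefficients. Hence $z$, $\xi$, $\delta_0f_i$ and $du/dx=\delta_0^2/z$ all lie in $\mathfrak o[[x]]$ and converge on a fixed disc.

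The germs $v_i^{(j)}$ are obtained by at most $k$ integrations from

$$\frac{dv_i^{(k-1)}}{dx}=f_i\frac{du}{dx}\in\mathfrak o[[x]],\qquad \frac{dv_i^{(j)}}{dx}=v_i^{(j+1)}\frac{du}{dx}.$$

They converge on the same disc, and $n_0D_T^kv_i^{(j)}$ has coefficients in $\mathfrak o$ modulo $x^T$. This gives (a), and (c) after shrinking the disc. All the recursions commute with $\sigma$, which gives (b). ∎

## 3. Proof of Theorem 5

Fix $Q$. Discard the boundedly many $\theta$ with $\delta(e^{2\pi\mathrm i\theta})=0$. Let $\theta_1,\dots,\theta_J$ be the remaining rationals counted in the theorem. We may assume $J\ge1$, and clearly $J\le Q^2$. Put $u_\nu=2\pi\mathrm i\theta_\nu$, let $P_\nu\in\Omega^\circ$ be the corresponding point, and let $\gamma_\nu=(w_i(u_\nu))_i\in\mathbb C^m$.

The letter $C$ denotes constants independent of $Q$, of $\ell$, and of the parameter $T$ introduced below. Constants implied by $O_Q$ may depend on $Q$ and on all choices in Steps 1 and 2, but not on $T$.

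### Step 1. Rational initial conditions

By hypothesis, $\gamma_\nu$ lies in the image of a linear map $\mathbb C^r\to\mathbb C^m$ with rational matrix. Let $Z_\nu\subset\mathbb Q^m$ be the image of $\{0,\dots,\ell\}^r$ under this map. Lagrange interpolation gives:

$$\text{a polynomial of degree}\le\ell\text{ vanishing on }A_\gamma\text{ for all }\gamma\in Z_\nu\text{ vanishes on }A_{\gamma_\nu}.\tag{3}$$

Let $\mathcal P$ be the set of $P\in\mathcal C$ for which $z(P)$ is a root of unity of order at most $Q$. If this order is $q$, put

$$S_P=\bigcup_{\nu:\ \operatorname{den}\theta_\nu=q}\ \bigcup_{\gamma\in Z_\nu}A_\gamma.$$

The set $\mathcal P$ is Galois stable, and $S_{\sigma P}=S_P$. For a nonzero submodule $\mathcal N$, define

$$s_P(\mathcal N)=\operatorname{rk}(\mathcal N_P,S_P),\qquad s(\mathcal N)=\sum_{P\in\mathcal P}s_P(\mathcal N).$$

Each $\nu$ contributes to $S_P$ for at most $dQ$ points $P$. So Lemma 7 and (3) give

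$$J\,b(\mathcal N)\le s(\mathcal N)\le dQJ(\ell+1)^r\,b(\mathcal N).\tag{4}$$

For $\mathcal M$ itself,

$$\dim_K\mathcal M=\binom{\ell+mk}{mk},\qquad b(\mathcal M)=\binom{\ell+mk-m}{mk-m}.$$

Hence $s(\mathcal M)/\dim_K\mathcal M\le CQ^3\ell^{r-m}$. We fix an integer $\ell\ge1$ such that

$$\ell\le CQ^{3/(m-r)},\qquad s(\mathcal M)\le\dim_K\mathcal M.\tag{5}$$

### Step 2. A submodule of minimal slope

The ratio $s(\mathcal N)/\dim_K\mathcal N$ takes finitely many values on nonzero submodules. Choose $\mathcal N$ minimizing it, and write

$$n=\dim_K\mathcal N,\qquad s=s(\mathcal N),\qquad b=b(\mathcal N).$$

By (4) and (5), $0<s\le n$. Choose a basis $F_1,\dots,F_{dn}$ of $\mathcal N$ over $\mathbb Q(z)$ with all $F_j\in R[Y]$.

Rational points are Zariski dense in $S_P$. So we can choose a set $\mathcal Y_P\subset S_P\cap\mathbb Q^{mk}$ of $s_P(\mathcal N)$ points whose evaluations on $\mathcal N_P$ form a basis of the span of all evaluations at $S_P$. A local basis at $P$ is also a local basis at $\sigma P$, with conjugate values. We may therefore take $\mathcal Y_{\sigma P}=\mathcal Y_P$. Let $n_0$ be a common denominator of all the chosen points.

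### Step 3. The matrix

Let $T$ be large, and put

$$L=\Big\lfloor\frac{sT}{dn}\Big\rfloor-c_0\le T,\qquad \Lambda=(n_0D_T^k)^\ell.$$

Here $c_0\ge0$ is an integer independent of $T$, to be fixed in Step 4. Define a matrix $\mathbf A$ as follows.

- Its rows are indexed by $(P,y,t)$, with $P\in\mathcal P$, $y\in\mathcal Y_P$ and $0\le t<T$.
- Its columns are indexed by the polynomials $F=z^lF_j$, with $0\le l<L$ and $1\le j\le dn$.
- Its entries are $\Lambda\,[x^t]F^{P,y}$.

There are $sT$ rows and $dnL=sT-O_Q(1)$ columns. By Lemma 8, the entries are algebraic integers and the Galois group permutes the rows. By Cauchy's inequality, the entries are at most $O_Q(1)\,\Lambda\,2^T\varepsilon^{-T}$ in absolute value. For large $T$ this is at most $e^{C\ell T}$.

### Step 4. The columns are independent if $c_0$ is large enough

Suppose they are dependent. The kernel of $\mathbf A$ is Galois stable, so it contains a nonzero rational vector. This gives

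$$0\ne F=\sum_jp_j(z)F_j,\qquad p_j\in\mathbb Q[z],\quad\deg p_j<L,$$

such that $F^{P,y}$ vanishes to order at least $T$ at $P$ for all $P\in\mathcal P$ and $y\in\mathcal Y_P$. By (1), the same holds for all $y\in S_P$.

Let $\mathcal N_1\subset\mathcal N$ be the submodule generated by $F$, and let $n_1$ be its dimension. The elements $E_a=(\delta\nabla)^aF$, for $0\le a<n_1$, form a $K$-basis of $\mathcal N_1$. Their coefficients lie in $\mathbb Q\otimes R$. Written in the basis $1,\xi,\dots,\xi^{d-1}$, these coefficients have degree at most $L+O_Q(1)$ in $z$.

Let $W\in\mathbb Q\otimes R$ be a nonzero $n_1\times n_1$ minor of the coefficient matrix of the $E_a$. Its norm to $\mathbb Q(z)$ is a nonzero polynomial of degree at most $dn_1L+O_Q(1)$. Therefore

$$\sum_{P\in\mathcal P}\operatorname{ord}_PW\le dn_1L+O_Q(1).\tag{6}$$

Fix $P\in\mathcal P$ and a local basis $(B_j)$ of $\mathcal N_1$ at $P$. Write $E_a=\sum_jh_{aj}B_j$ with $h_{aj}\in\mathcal O_P$. Then $\det(h_{aj})$ divides $W$ in $\mathcal O_P$.

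Choose points $y_1,\dots,y_{n_1}$ whose evaluations form a basis of the dual of $(\mathcal N_1)_P$, with $s_P(\mathcal N_1)$ of them in $S_P$. In the identity

$$\big(E_a^{P,y_l}\big)=(h_{aj})\big(B_j^{P,y_l}\big),$$

the last matrix is invertible at $P$. The left side has $s_P(\mathcal N_1)$ columns vanishing to order at least $T-n_1$. Hence

$$\operatorname{ord}_PW\ge s_P(\mathcal N_1)(T-n_1).$$

Sum over $P$ and use (6), the bounds $n_1\le n$ and $s(\mathcal N_1)\le s$, and the minimality of $\mathcal N$:

$$L\ge\frac{s(\mathcal N_1)}{dn_1}T-O_Q(1)\ge\frac{s}{dn}T-O_Q(1).$$

The last error term does not depend on $F$ or on $c_0$. Taking $c_0$ larger than it gives a contradiction.

### Step 5. The matrix is close to one of smaller rank

For $a\in\mathbb C$ and $c\in\mathbb C^{m(k-1)}$, put

$$v_i^{a,c}(u)=w_i(u)+\sum_{j=1}^{k-1}c_{ij}(u-a)^j.$$

These functions solve $v_i^{(k)}=f_i$ on all of $\Omega$. Let $y_\nu(c)$ be the initial condition of $v^{u_\nu,c}$ at $u_\nu$. The map $c\mapsto y_\nu(c)$ is an affine bijection onto $A_{\gamma_\nu}$.

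By Lemma 7(a), a generic choice of $c^1,\dots,c^b$ makes the evaluations at $y_\nu(c^1),\dots,y_\nu(c^b)$ independent on $\mathcal N_{P_\nu}$, for all $\nu$ simultaneously. Fix such a choice, independently of $T$. By (3), these evaluations are linear combinations of the evaluations at $\mathcal Y_{P_\nu}$. Complete the matrix of these combinations to an invertible square matrix, and apply it to the rows $(P_\nu,y,t)$ for each $t$.

By (1), we obtain a block diagonal matrix $\mathbf U$, with $\mathbf U^{\pm1}$ of norm $O_Q(1)$, such that $\mathbf U\mathbf A$ contains the $JbT$ rows

$$\Big(\Lambda\,[x^t]F^{P_\nu,y_\nu(c^h)}\Big)_F,\qquad 1\le\nu\le J,\quad 1\le h\le b,\quad 0\le t<T.\tag{7}$$

Now substitute $v^{a,c^h}$ and its derivatives into a column polynomial $F$. The result is a polynomial in $a$ of degree at most $(k-1)\ell<k\ell$. Its coefficients are holomorphic on $\Omega$. Since $L\le T$, they are bounded by $O_Q(1)e^{CT}$ on $|u-u_*|\le4\tau$. With $\omega=(u-u_*)/(4\tau)$, the result is therefore

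$$\sum_{0\le i<k\ell}\ \sum_{j\ge0}\psi_{h,i,j}(F)\,a^i\omega^j,\qquad|\psi_{h,i,j}(F)|\le O_Q(1)e^{CT}.$$

Thus the row (7) equals

$$\Lambda\sum_{0\le i<k\ell}\ \sum_{j\ge0}u_\nu^i\,\big([x^t]\omega^j\big)\,\psi_{h,i,j},\tag{8}$$

where $x$ is the coordinate at $P_\nu$. The row vectors $\psi_{h,i,j}$ do not depend on $\nu$ or $t$.

By Lemma 8(c), $|\omega|\le1/2$ on $|x|\le\varepsilon$. So $|[x^t]\omega^j|\le\varepsilon^{-T}2^{-j}$. Truncate (8) to the terms with

$$j<j_0=\Big\lfloor\frac{JT}{2k\ell}\Big\rfloor.$$

The $JbT$ truncated rows lie in the span of $bk\ell j_0\le JbT/2$ vectors. Multiplying back by $\mathbf U^{-1}$, we obtain for large $T$ a decomposition $\mathbf A=\mathbf A_0+\mathbf A_1$ with

$$\operatorname{rank}\mathbf A_0\le sT-\tfrac12JbT,\qquad|\mathbf A_0|\le e^{C\ell T},\qquad|\mathbf A_1|\le e^{C\ell T}2^{-j_0}.\tag{9}$$

Here $|\cdot|$ denotes the largest absolute value of an entry.

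### Step 6. Conclusion

By Step 4, $\mathbf A$ has a nonzero minor of size $dnL$. This minor is an algebraic integer, so one of its conjugates has absolute value at least $1$. The Galois group permutes the rows, so that conjugate is, up to sign, another minor $\Delta$ of the same size.

Expand $\Delta$ multilinearly in its rows, using $\mathbf A=\mathbf A_0+\mathbf A_1$. There are $2^{dnL}$ terms. By (9), each nonzero term uses at least

$$dnL-\operatorname{rank}\mathbf A_0\ge\tfrac12JbT-O_Q(1)$$

rows of $\mathbf A_1$. Consequently

$$0\le\log|\Delta|\le C\ell sT^2-\frac{\log2}{4k\ell}J^2bT^2+O_Q(T\log T).$$

Let $T\to\infty$ with $Q$ fixed. We obtain $J^2b\le C\ell^2s$. By (4) and (5),

$$J\le CQ\ell^{r+2}\le CQ^{1+3(r+2)/(m-r)}.$$

This proves Theorem 5. ∎

## 4. Proof of Theorem 4

Put $f=w^{(k)}$. Let $\mathcal X$ be the Riemann surface of $f$ over the $z$-sphere, with the fibres over $0$, $\infty$, the branch points and the poles removed. It is connected. A **branch of $f$** means a germ in the $u$-plane obtained from a germ of $f$ on $\mathcal X$ by a choice of $u=\log z$.

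**Lemma 9.** *There is an infinite set $\Pi$ of primes with the following property. If $p_1,\dots,p_m\in\Pi$ are distinct, and $g_i$ are branches of $f$ such that the germs $g_i(p_iu)$ are defined at a common point, then every nontrivial linear combination of the $g_i(p_iu)$ is nondegenerate.*

*Proof.* The periods of $du$ on $\mathcal X$ form a group $2\pi\mathrm i\kappa\mathbb Z$, with $\kappa\ge1$ an integer. We claim that there is a loop in $\mathcal X$ with $\oint du=0$ and $\oint f\,du\ne0$.

Otherwise the period homomorphism of $f\,du$ factors through that of $du$. Then $(f-c)\,du$ has no periods for some constant $c$. Its primitive is single-valued on $\mathcal X$ and meromorphic at the punctures, hence algebraic. This contradicts nondegeneracy.

This loop lifts to a closed loop $\Gamma$ in the $u$-plane. Let $g$ be any branch of $f$. Since $\mathcal X$ is connected, for every $j$ in some residue class modulo $\kappa$ we can continue $g$ to a germ that returns to itself along $\Gamma+2\pi\mathrm ij$ and has nonzero integral there.

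We choose the primes inductively, in increasing order. Given finitely many of them, take a small disc $\mathbb D$, centred on the imaginary axis, on which all the functions $g(p'u)$ for the chosen primes $p'$ extend holomorphically. If $p$ is large enough, every residue class modulo $\kappa$ contains a $j$ with $(\Gamma+2\pi\mathrm ij)/p\subset\mathbb D$. Take such a $p$ as the next prime.

Let $\varphi$ be a nontrivial combination, and let $p$ be the largest prime with a nonzero coefficient. Continue $\varphi$, avoiding the discrete set of singularities, to the appropriate loop $(\Gamma+2\pi\mathrm ij)/p$. The term belonging to $p$ has nonzero integral around it. The other terms, and all constants, have integral zero. So for any $c$, a primitive of $\varphi-c$ gains the same nonzero constant on each circuit. It has infinitely many branches and is not algebraic. ∎

*Proof of Theorem 4.* An interval of length $\epsilon$ contains at most $\epsilon Q^2+Q$ rationals of denominator at most $Q$. It therefore suffices to treat a compact interval $I_0\subset I$ of length less than $1$.

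Let $\dim_{\mathbb Q}V=r\ge1$, and put

$$\mathcal B=\{\theta\in I_0\cap\mathbb Q:w(2\pi\mathrm i\theta)\in V\},\qquad m=7r+12.$$

Suppose that for some $\eta>0$ and infinitely many $Q$, the set $\mathcal B$ contains at least $\eta Q^2$ rationals of denominator at most $Q$.

Let $\mathcal F_Q$ be the set of rationals in $[0,1)$ with denominator at most $Q$, so $|\mathcal F_Q|\le Q^2$. Let $p$ be a prime. Multiplication by $p$ modulo $1$ permutes the elements of $\mathcal F_Q$ with denominator prime to $p$, and there are at most $Q^2/p$ other elements. For $p>2/\eta$ and the above values of $Q$, the set

$$\mathcal B_p=\{\theta\in\mathcal F_Q:p\theta\in\mathcal B+\mathbb Z\}$$

therefore has at least $\eta Q^2/2$ elements.

Fix $N\ge4m/\eta$ such primes in $\Pi$. Then $\sum_p|\mathcal B_p|\ge2mQ^2$. Hence at least $mQ^2/N$ elements of $\mathcal F_Q$ lie in $m$ or more of these sets.

By the pigeonhole principle, there are distinct primes $p_1,\dots,p_m\in\Pi$, integers $a_1,\dots,a_m$ and $\eta_1>0$ with the following property. For infinitely many $Q$, at least $\eta_1Q^2$ elements $\theta\in\mathcal F_Q$ satisfy

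$$p_i\theta-a_i\in\mathcal B\qquad(1\le i\le m).$$

All these $\theta$ lie in the compact interval $I_1=\{\theta:p_i\theta-a_i\in I_0\text{ for all }i\}$.

The functions $w_i(u)=w(p_iu-2\pi\mathrm ia_i)$ are holomorphic near $2\pi\mathrm iI_1$, and their values at the points just found lie in $V$. By Lemma 9, their $k$-th derivatives satisfy the hypothesis of Theorem 5. Cover $2\pi\mathrm iI_1$ by finitely many small discs and apply that theorem. Since $3(r+2)/(m-r)=1/2$, the number of such $\theta$ is $O(Q^{3/2})$. This is a contradiction. ∎

## 5. Applications

**Lemma 10.** *If $y\ne0$ is algebraic over $\mathbb C(z)$ and $y'/y$ is not constant, then $y'/y$ is nondegenerate.*

*Proof.* Otherwise $dy/y-c\,dz/z=dh$ on some compact Riemann surface, with $h$ meromorphic. The left side has only simple poles, so $h$ has no poles. Then $h$ is constant and $y'/y=c$. ∎

**Corollary 11.** *Let $\beta$ be real-analytic and not affine on $I$. Suppose that the function $e^{2\pi\mathrm i\beta(\theta)}$ is algebraic over $\mathbb Q(e^{2\pi\mathrm i\theta})$. Then every primitive of $\beta$ is dispersed.*

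*Proof.* Put $w(2\pi\mathrm i\theta)=(2\pi\mathrm i)^2\int\beta\,d\theta$ and $y=e^{2\pi\mathrm i\beta}$. Then $w''=y'/y$ is algebraic over $\mathbb Q(z)$ and is not constant. Apply Lemma 10 and Theorem 4. ∎

### Proof of Theorem 1

We use three standard facts.

1. The invariant $\operatorname{cs}(M,\alpha)$ is the value of a class in $H^3(\mathrm{SU}(2)^{\mathrm{discrete}};\mathbb R/\mathbb Z)$ on the image of $[M]$ [CS]. It is therefore invariant under flat cobordism, and pullback along a map of degree $n$ multiplies it by $n$.

2. The Kirk–Klassen formula [KK, Theorem 4.2]. Suppose two SU(2) representations of $\pi_1M$ are joined by a smooth path of representations of the complement of a knot in $M$. Suppose the meridian and longitude have diagonal holonomy along the path, with first entries $e^{2\pi\mathrm ia(t)}$ and $e^{2\pi\mathrm ib(t)}$. Then the two Chern–Simons invariants differ by $\pm2\int b\,da$ modulo $\mathbb Z$. The sign depends on orientation conventions.

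3. For a knot in $S^3$, the pairs of meridian and longitude eigenvalues of $\mathrm{SL}_2(\mathbb C)$ representations satisfy a nonzero polynomial with integer coefficients [CCGLS].

By fact 3 and Corollary 11, the function $\theta\mapsto\int_{\theta_0}^\theta\beta$ is dispersed for any curved arc. Take $\theta_0\in I$ rational, with denominator $q_0$, and let $\theta$ have denominator $q$.

The branch knot in $\Sigma_{qq_0}$ has meridian $\mu^{qq_0}$ and longitude $\lambda$. The natural maps from $\Sigma_{qq_0}$ to $\Sigma_q$ and $\Sigma_{q_0}$ have degrees $q_0$ and $q$. Facts 1 and 2 give

$$q_0\operatorname{cs}(\Sigma_q,\alpha_\theta)\equiv q\operatorname{cs}(\Sigma_{q_0},\alpha_{\theta_0})\pm2qq_0\int_{\theta_0}^\theta\beta\pmod{\mathbb Z}.$$

The first term on the right stays in a fixed finite-dimensional $\mathbb Q$-space. So the Chern–Simons invariants are dispersed.

For any SU(2) representation $\alpha$ of a closed oriented 3-manifold $M$, apply the Atiyah–Patodi–Singer theorem to the signature operator on $[0,1]\times M$, twisted by a connection joining the trivial connection to $\alpha$. The twisting contributes $4\operatorname{ch}_2$ to the index density; compare [FL, (58)–(60)]. Hence

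$$\rho(M,\alpha)\equiv\pm4\operatorname{cs}(M,\alpha)\pmod{\mathbb Q}.\tag{10}$$

So the rho invariants are dispersed as well.

It remains to construct the arc for the figure-eight knot. Its group is generated by two meridians $\mu$ and $\mu_1$. Put $\chi=\operatorname{tr}\mu=\operatorname{tr}\mu_1$ and $t=\operatorname{tr}\mu\mu_1$. An irreducible pair of matrices with these traces defines a representation exactly when

$$t^2-(1+\chi^2)t+2\chi^2-1=0,$$

and then $\operatorname{tr}\lambda=\chi^4-5\chi^2+2$; see [Ri, CCGLS].

For $\chi=2\cos2\pi\theta$ with $1/6<\theta<1/3$, the discriminant $(1-\chi^2)(5-\chi^2)$ is positive. The quadratic is positive at $t=\chi^2-2$ and at $t=2$, and its vertex lies between them. So both roots lie in $(\chi^2-2,2)$. This interval is exactly the range of $t$ for noncommuting pairs in SU(2) of trace $\chi$.

Either root therefore gives a real-analytic arc of SU(2) representations, with

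$$2\cos2\pi\beta(\theta)=2\cos8\pi\theta-2\cos4\pi\theta-2.$$

The right side involves five distinct exponentials in $\theta$. If $\beta$ were affine, the left side would involve at most two. So the arc is curved. ∎

### Proof of Corollary 2

We show that every pair $(M,\alpha)$, with $M$ a closed connected oriented 3-manifold and $\alpha$ an SU(2) representation, is flat cobordant to such a pair with $M$ an integral homology sphere.

The conjugates of the binary icosahedral group generate SU(2). So the image of $\alpha$ lies in a subgroup $G$ generated by finitely many of these conjugates. This group is finitely generated and perfect. After attaching 1-handles, we may assume that $\alpha$ maps onto $G$.

Present $M$ by integral surgery on a link $\mathcal L\subset S^3$, with linking matrix $B$. The commutator subgroup of $\pi_1(S^3\setminus\mathcal L)$ maps onto $G$. Each meridian of $\mathcal L$ is therefore homologous, in $S^3\setminus\mathcal L$, to a knot on which $\alpha$ is trivial. Choose these new knots disjoint. By crossing changes among them, make their mutual linking numbers zero.

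Attach 0-framed 2-handles along the new knots. The representation extends over this cobordism. The new boundary has linking matrix

$$\begin{pmatrix}B&\mathrm{Id}\\\mathrm{Id}&0\end{pmatrix},$$

which is unimodular. So it is an integral homology sphere. The first two assertions now follow from Theorem 1, fact 1 and (10).

In dimension $4n+3$, the function $\tilde\rho$ of [FL, §10.3] is zero. The locally constant function of [FL, Theorem 10.4], conjectured there to be rational, is thus $-\rho$ modulo $\mathbb Z$. The product formula gives $\rho(M\times\mathbb{CP}^{2n},\alpha)=\rho(M,\alpha)$. So this function takes irrational values in every such dimension. ∎

### Proof of Theorem 3

(a) Let $2\pi\beta(\theta)$ be the edge length of the tetrahedron. Inverting the Gram matrix of its faces gives

$$\cos2\pi\beta=\frac{\cos2\pi\theta}{1-2\cos2\pi\theta}.$$

So $e^{2\pi\mathrm i\beta}$ is algebraic over $\mathbb Q(e^{2\pi\mathrm i\theta})$. The right side is not an entire function of $\theta$, so $\beta$ is not affine. Schläfli's formula gives $d\operatorname{Vol}=12\pi^2\beta\,d\theta$. Apply Corollary 11.

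(b) For $w(u)=\operatorname{Li}_k(e^u)$ we have $w^{(k)}=z/(1-z)=y'/y$, where $y=(1-z)^{-1}$. By Lemma 10 and Theorem 4, $\operatorname{Li}_k(e^{2\pi\mathrm i\theta})$ is dispersed on $(0,1)$.

The series in (b) is the imaginary part of this function for even $k$, and the real part for odd $k$. In both cases the other part is a rational multiple of $\pi^kB_k(\theta)$, where $B_k$ is the Bernoulli polynomial. It lies in $\mathbb Q\pi^k$ for rational $\theta$, so the series in (b) is dispersed. ∎
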